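# Infinitely many solutions at the critical exponent without symmetry: the pure Neumann Lane–Emden system and the Yamabe equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical Lane–Emden system with pure Neumann boundary conditions has infinitely many solutions in every smooth bounded domain. The result covers all critical pairs $p,q\ge1$ when $N\ge5$, and the scalar equation in every dimension $N\ge3$. The same method gives infinitely many sign-changing solutions of the Yamabe equation on every closed manifold of positive Yamabe type that has dimension $3\le N\le9$ or is locally conformally flat. No symmetry or genericity is assumed.

## 1. Introduction

We write $t^p=|t|^{p-1}t$ and $t^q=|t|^{q-1}t$ for real $t$. Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a bounded connected smooth domain. Consider
$$-\Delta u=v^q,\quad -\Delta v=u^p\ \text{ in }\Omega,\qquad \partial_\nu u=\partial_\nu v=0\ \text{ on }\partial\Omega, \tag{1.1}$$
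on the critical hyperbola
$$\frac1{p+1}+\frac1{q+1}=\frac{N-2}N. \tag{1.2}$$
All nontrivial solutions change sign.

Comte and Knaap [CK] found a solution for $p=q$ and $N\ge4$. Pistoia, Schiera and Tavares [PST] found a least energy solution when $\min\{p,q\}$ exceeds $\frac73$ ($N=4$), $\frac{17}{13}$ ($N=5$) or $\frac{N+2}{2(N-2)}$ ($N\ge6$), and also near the biharmonic case. Saldaña, Schiera and Tavares [SST] obtained infinitely many solutions strictly below the hyperbola. On the hyperbola, a ball carries no nontrivial radial solution [WZ]. The infinite families that I know of for critical Neumann equations use symmetries of the domain [WWY, W].

**Theorem A.** *Let $(p,q)$ satisfy (1.2), and assume one of the following:*

- *$N\ge5$ and $p,q\ge1$;*
- *$N=4$ and $p,q\ge2$;*
- *$N=3$ and $p=q=5$.*

*Then, for every $\Omega$, system (1.1) has a sequence of classical solutions $(u_n,v_n)$ with pairwise distinct energies. Labelling the exponents so that $q\le p$, we have $\max u_n\to\infty$ and $\min u_n\to0$. If $p=q$, then $u_n=v_n$.*

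This includes the equation $-\Delta u=|u|^{4/(N-2)}u$ for all $N\ge3$. It also includes $\Delta^2u=|u|^{8/(N-4)}u$, with $\partial_\nu u=\partial_\nu\Delta u=0$, for all $N\ge5$. For $N=3$, and for $N=4$ with $2\le\min\{p,q\}\le\frac73$, I know of no earlier result giving even one nontrivial solution in a general domain.

The method also applies to the Yamabe equation on a closed connected Riemannian manifold $(M,g)$:
$$L_gu:=-\Delta_gu+\frac{N-2}{4(N-1)}\,\mathrm{Scal}_g\,u=|u|^{\frac4{N-2}}u. \tag{1.3}$$
Infinitely many sign-changing solutions are known on the sphere [D, DMPP] and under symmetry assumptions, see for example [CF]. Without symmetry, Ammann and Humbert [AH] found one sign-changing solution when $L_g>0$, $N\ge11$ and $g$ is not locally conformally flat. Clapp, Pistoia and Tavares [CPT] also treated $N=10$ under a condition on the Weyl tensor. The general multiplicity problem is recorded as largely open in [CF].

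**Theorem B.** *Suppose $L_g$ is positive definite, and that either $3\le N\le9$, or $N\ge3$ and $g$ is locally conformally flat. Then (1.3) has infinitely many sign-changing solutions with pairwise distinct energies.*

Together with [AH], this gives a sign-changing solution on every closed manifold of positive Yamabe type and dimension $N\neq10$. The hypotheses of Theorem B also appear in the construction of Robert and Vétois [RV] for the slightly subcritical equation.

**Method.** We place $k$ positive bubbles, with charges $a_i$ and centres $\xi_i$, on a negative background. For the scalar Neumann problem with background $-c$, the reduced energy is, up to constants,
$$c\sum_i a_i-|c|^{p+1}-\sum_{i,j}G_{ij}a_ia_j,$$
where $G_{ij}$ is a Green matrix. There are three steps.

1. We carry out the reduction in $L^\infty$, uniformly in $k$, on all configurations where the total charge is small and each bubble feels a bounded potential.
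2. A Borsuk–Ulam argument shows that the configurations lying on a curve link with a set on which the reduced energy is positive. Curves have zero capacity, so the min-max levels are positive and tend to zero as $k\to\infty$.
3. Bubbles may disappear along a Palais–Smale sequence, but each removes exactly one quantum of energy. The weak limit therefore retains the min-max level modulo this quantum.

The use of the number of bubbles as a large parameter comes from [BC, WWY, DMPP]. The parity argument in Lemma 2.1 is modelled on Gromov's proof of the waist inequality [G].

The remaining exponents on (1.2) are not covered. Neither is the question in [PST] about *least energy* solutions on the whole hyperbola. We use $p,q\ge1$ for differentiability and, when $p\ne q$, we use $\min\{p,q\}(N-3)\ge2$ for the capacity estimate.

**Notation.** Constants, including those in $\lesssim$ and $\asymp$, do not depend on $k$ unless this is indicated. $\Gamma$ is the fundamental solution of $-\Delta$ in $\mathbb R^N$. *Newton's theorem* is the identity $(\Gamma*f)(x)=\int\min\{\Gamma(x),\Gamma(y)\}f(y)\,dy$ for radial $f\ge0$.

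## 2. A min-max principle

Let $M$ be $\Omega$ or a closed manifold. Fix a continuous map $\pi:M\to\mathbb R^{N-1}$ with two properties:

- for $0<r<1$, every fibre is covered by $C/r$ sets of diameter at most $r$;
- in some smooth chart, $\pi$ is the projection onto the first $N-1$ coordinates, up to a translation.

For $\Omega$, take a coordinate projection. For a closed manifold, take a smooth triangulation, send the vertices to points in general position, and extend affinely. Each fibre is then a union of boundedly many segments.

Suppose $\xi_1,\dots,\xi_k$ lie in one fibre, and put $n_i(r)=\#\{j\ne i:\operatorname{dist}(\xi_i,\xi_j)\le r\}$. The Cauchy–Schwarz inequality gives
$$\frac1k\sum_in_i(r)\ge\frac{kr}C-1. \tag{2.1}$$

Let $k=2^m$, and let $\mathrm{Conf}_k(M)$ be the space of $k$-tuples of distinct points. Our parameters are
$$\omega=(a,\xi,s,\zeta)\in\mathcal P=(0,\infty)^k\times\mathrm{Conf}_k(M)\times\mathbb R^{n'}\times\mathbb R^{n''},\qquad A=\sum_ia_i .$$
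We allow $n''=0$. Permutations of the labels act freely on $\mathcal P$, and invariant objects are called *symmetric*.

Label the points by words $w\in\{\pm1\}^m$. Given unit vectors $e_v\in S^{N-1}$, indexed by the $k-1$ words $v$ of length less than $m$, set
$$\xi_w=r\sum_{l=1}^m4^{-l}w_l\,e_{w_1\dots w_{l-1}}$$
in the above chart, with $r$ small and fixed. These points are distinct. Let $\mathcal C\subset\mathrm{Conf}_k(M)$ be the compact set of all such configurations. Given $A_0>0$, a point $\zeta_0$, and a continuous map $s_0:\mathbb R^{n''}\to\mathbb R^{n'}$, define the closed sets
$$\Sigma=\{a_1=\dots=a_k,\ \pi(\xi_1)=\dots=\pi(\xi_k),\ \zeta=\zeta_0\},$$
$$\Lambda=\{A=A_0,\ \xi\in\mathcal C,\ s=s_0(\zeta)\}.$$

**Lemma 2.1.** *Let $F_t$ be the flow of a smooth, symmetric, compactly supported vector field on $\mathcal P$. Then $F_t(\Sigma)\cap\Lambda\ne\emptyset$ for all $t$.*

*Proof.* Let $\mathbb W=\mathbb R^k/\mathbb R(1,\dots,1)$. The set $\Sigma$ is the zero set of the equivariant map
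$$\Pi(\omega)=\big([\log a_w]_w,\ [\pi(\xi_w)]_w,\ \zeta-\zeta_0\big)\in\mathbb W\times\mathbb W^{N-1}\times\mathbb R^{n''}.$$
The formula for $\xi_w$ is an expansion in the Haar basis of $\mathbb W$. Hence $\Lambda\cong\mathbb W\times(S^{N-1})^{k-1}\times\mathbb R^{n''}$, which has the dimension of the target. In these coordinates, $\Pi$ is the identity on the first factor and a translation on the last. On the middle factor it is the coordinate projection of each $e_v$, followed by a linear isomorphism.

Thus $\Pi|_\Lambda$ has exactly $2^{k-1}$ zeros, given by $e_v=\pm(0,\dots,0,1)$, and they are nondegenerate. The automorphism group $\mathcal G$ of the binary tree of words has order $2^{k-1}$ and acts freely on $\Lambda$. So $\Pi$ defines a section of a vector bundle over $\Lambda/\mathcal G$ with exactly one zero, which is nondegenerate.

The section defined by $\Pi\circ F_{-t}$ agrees with it outside a compact set. By invariance of the intersection number modulo 2, it also has a zero. ∎

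Below, $|s|$ is the maximum norm, and $a'\le a$ is meant componentwise.

**Proposition 2.2.** *Let $\Theta(a,\xi,\zeta)\ge0$ be continuous and symmetric, let $Q\ge1$, and set $\mathcal D=\{\Theta\le3Q,\ |s|\le3\}$. Let $\Psi$ be symmetric and $C^1$ near $\mathcal D$, and let $\ell_0\le\ell_1$. Assume:*

- **(H1)** *$\mathcal D\cap\{\min a_i\ge\delta\}$ is compact for each $\delta>0$. If $\Theta(a,\xi,\zeta)\le1$ and $a'\le a$, then $\Theta(a',\xi,\zeta)\le Q$.*
- **(H2)** *On $\mathcal D$, $s_l\partial_{s_l}\Psi<0$ wherever $|s_l|\ge1$.*
- **(H3)** *If a point of $\mathcal D$ satisfies $\Theta\ge1$, $\partial_s\Psi=0$ and $\partial_{a_i}\Psi\ge0$ for all $i$, then $\Psi>\ell_1$ there.*
- **(H4)** *$\Psi\le\ell_1$ on $\Sigma\cap\mathcal D$, and $A$ is bounded away from zero on $\Sigma\cap\mathcal D\cap\{\Psi\ge\ell_0\}$.*
- **(H5)** *$\Sigma\cap\Lambda\subset\mathcal D$. On $\Lambda\cap\mathcal D\cap\{\Psi\le\ell_1\}$ we have $\Psi\ge\ell_0$, $\Theta<1$ and $|s|<1$.*

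*Then for every $n\geq 1$ there is a point of $\mathcal D$ at which*
$$\ell_0\le\Psi\le\ell_1,\qquad\partial_{(\xi,s,\zeta)}\Psi=0,\qquad0\le a_i\partial_{a_i}\Psi\le\tfrac1n\ \text{ for all }i. \tag{2.2}$$

*Proof.* Suppose that for some $n$ no point of $\mathcal E=\mathcal D\cap\{\ell_0\le\Psi\le\ell_1\}$ satisfies (2.2). We construct a smooth symmetric vector field $X$ such that:

1. $X\Psi\le0$, and $X\Psi\le-1$ on $\mathcal E$;
2. $X\log a_i\ge-n$;
3. where $\Theta\ge1$, the field fixes $\xi$ and $\zeta$, and $Xa_i\ge0$ for all $i$;
4. $s_l\,Xs_l\ge0$ where $|s_l|\ge1$.

By a partition of unity and averaging over permutations, it suffices to do this near each point of $\mathcal E$. If some $|s_l|\ge1$ at the point, use a large multiple of $s_l\partial_{s_l}$. Otherwise work inside $\{|s|<1\}$. If some $\partial_{s_l}\Psi\ne0$ or some $\partial_{a_i}\Psi<0$, use a large multiple of $\pm\partial_{s_l}$ or of $\partial_{a_i}$. In the remaining case, (H3) lets us work inside $\{\Theta<1\}$. Since (2.2) fails, we can use either a field in the $(\xi,\zeta)$ directions or $-na_i\partial_{a_i}$.

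Let $t_1=\ell_1-\ell_0+1$, and let $\delta>0$ be a lower bound for the $a_i$ on $\Sigma\cap\mathcal E$. Multiply $X$ by a symmetric cutoff with compact support in $\mathcal D$ that equals 1 on
$$\{\Theta\le2Q,\ |s|\le2,\ \min a_i\ge\delta e^{-nt_1}\}.$$
By Lemma 2.1, some trajectory starts in $\Sigma$ and is in $\Lambda$ at time $t_1$. It lies in $\mathcal D$, because points outside $\mathcal D$ are stationary and $\Sigma\cap\Lambda\subset\mathcal D$. By (H4) and (H5), it stays in $\mathcal E$ and ends in $\{\Theta<1,\ |s|<1\}$.

Property 4 then gives $|s|\le1$ throughout. If $\Theta>Q$ at some time, consider the next time at which $\Theta=1$. In between, $a$ is nondecreasing and $(\xi,\zeta)$ is fixed, which contradicts (H1). Finally, property 2 gives $a_i\ge\delta e^{-nt_1}$.

The cutoff therefore equals 1 along the trajectory, and $\Psi$ drops by at least $t_1>\ell_1-\ell_0$. This is impossible. ∎

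## 3. A reduction uniform in the number of bubbles

Assume $q\le p$ and put $\alpha=(p+1)/p$.

### 3.1. Three functionals

On $\Omega$, let $G$ be the symmetric Neumann Green function, so that $-\Delta_xG=\delta_y-|\Omega|^{-1}$. Its additive constant is fixed in Lemma 4.1. Let $K$ be the operator with kernel $G$.

On a closed manifold, let $K=L_g^{-1}$. In Section 6 we split $K=K_0+K_1$, where $K_1\ge0$ is self-adjoint and its range $E$ is a finite-dimensional space of smooth functions.

We treat three cases. Each has a finite-dimensional background parameter $z$, a functional $J(f,z)$ and a map $\mathcal S(u,z)$.

**(I)** $M=\Omega$, $p=q$, $z=c_1\in\mathbb R$:
$$J=\frac1\alpha\int|f|^\alpha-\frac12\int fKf+c_1\int f,\qquad\mathcal S=K(u^p)-c_1.$$

**(II)** $M=\Omega$, $1\le q<p$, $z=(c_1,c_2)\in\mathbb R^2$:
$$J=\frac1\alpha\int|f|^\alpha-\frac1{q+1}\int|Kf-c_2|^{q+1}+c_1\int f,\qquad\mathcal S=K(v^q)-c_1,\quad v=K(u^p)-c_2.$$

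**(III)** $M$ closed, $p=q$, $z\in E$:
$$J=\frac1\alpha\int|f|^\alpha-\frac12\int fK_0f+\int zf+\frac12\int zK_1^{-1}z,\qquad\mathcal S=K_0(u^p)-z.$$

In each case $\partial_fJ=u-\mathcal S(u,z)$ at $f=u^p$, and $\mathcal S$ is $C^1$ on $L^\infty$. The condition $\partial_zJ=0$ reads $\int u^p=0$ in (I), $\int u^p=\int v^q=0$ in (II), and $z=-K_1(u^p)$ in (III).

By elliptic regularity, bounded critical points of $J$ therefore give classical solutions of (1.1) or (1.3). At such points $J=(\frac1\alpha-\frac1\mu)\int|u|^{p+1}$, where $\mu=q+1$ in (II) and $\mu=2$ otherwise.

### 3.2. Bubbles

Let $(U,V)$ be a positive, radially decreasing ground state on $\mathbb R^N$, so that $U=\Gamma*V^q$ and $V=\Gamma*U^p$ [L]. When $p=q$ we have $U=V$. Put
$$\sigma=\int U^p,\qquad I_*=\Big(\frac1\alpha-\frac1\mu\Big)\int U^{p+1}.$$
Newton's theorem and the asymptotics of [HV] give
$$V\le\sigma\Gamma,\qquad\lim_{|y|\to\infty}\frac V{\sigma\Gamma}=1,\qquad U(y)\asymp r^{2-N}\int_{B_r}V^q\quad(r=1+|y|). \tag{3.1}$$

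Define $\varepsilon_i$ by $a_i=\varepsilon_i^{N/(p+1)}$. In the Euclidean cases set $x_i(y)=\xi_i+\varepsilon_iy$ and
$$U_i(x_i(y))=a_i^{-1}U(y),\qquad V_i=\Gamma*U_i^p .$$
Then $\int U_i^p=\sigma a_i$ and $U_i=\Gamma*V_i^q$, and
$$V_i(x)\asymp a_i(\varepsilon_i+|x-\xi_i|)^{2-N}\le|x-\xi_i|^{-N/(q+1)}. \tag{3.2}$$

In (III) we use conformal normal coordinates depending smoothly on the centre [LP, EPV]. These are the normal coordinates of metrics $g_\xi=\psi_\xi^{4/(N-2)}g$ with $\psi_\xi(\xi)=1$, in which $\det g_\xi=1+O(r^4)$ and $\mathrm{Scal}_{g_\xi}=O(r^2)$. If $g$ is locally conformally flat, $g_\xi$ is taken flat near $\xi$. Set
$$x_i(y)=\exp^{g_{\xi_i}}_{\xi_i}(\varepsilon_iy),\qquad U_i(x_i(y))=\psi_{\xi_i}(x_i(y))\,\chi(\varepsilon_i|y|)\,a_i^{-1}U(y),$$
where $\chi$ is a fixed cutoff with small support, equal to 1 near 0. The choice of orthonormal frame does not affect the construction.

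Define an operator on $L^\infty(\mathbb R^N)$ by
$$T\varphi=\Gamma*(pU^{p-1}\varphi)\ \text{ in (I), (III)},\qquad T\varphi=\Gamma*\big(qV^{q-1}\,\Gamma*(pU^{p-1}\varphi)\big)\ \text{ in (II)}.$$
Let $Z_0,Z_1,\dots,Z_N$ be the derivatives of the Euclidean bubble with respect to $a$ and $\xi$ at $(1,0)$. Put $Z_l^*=pU^{p-1}Z_l$. Then $TZ_l=Z_l$, $|Z_l|\lesssim U$, $Z_l^*\in L^1$ and $\int Z_0^*=\sigma$. Fix $Y_l\in C_c^\infty(B_1)$, equal to $Z_l$ times a radial cutoff, with $\int Y_lZ_m^*=\delta_{lm}$.

**Lemma 3.1.** (a) *In the integral defining $T\varphi(y)$, restrict $y$ or one integration variable to $\mathbb R^N\setminus B_R$. The resulting operator has norm at most $\tau(R)$, where $\tau(R)\to0$ as $R\to\infty$.*

(b) *We have $\int Z_l^*(\varphi-T\varphi)=0$ for all $\varphi\in L^\infty$. The operator*
$$(\varphi,\lambda)\mapsto\Big(\varphi-T\varphi-\sum_l\lambda_lY_l,\ \Big(\int pU^{p-1}\varphi\,Y_l\Big)_l\Big)$$
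*is invertible on $L^\infty\times\mathbb R^{N+1}$.*

*Proof.* Let $\mathfrak s=\min\{N-2,\,q(N-2)-2\}$ and $r=1+|y|$. By (1.2), $q(N-2)-2=N\frac{q+1}{p+1}$, and so $p\mathfrak s>N$. Thus (3.1) gives $U^{p-1}\lesssim r^{\mathfrak s-N-\delta}$ for small $\delta>0$. We take $\mathfrak s/\delta\notin\mathbb N$.

Suppose $|\varphi|\lesssim r^{-t}$ with $0\le t<\mathfrak s-\delta$, and put $\psi=\Gamma*(pU^{p-1}\varphi)$. Then
$$|\psi|\lesssim r^{\mathfrak s+2-N-\delta-t},\qquad|T\varphi|\lesssim r^{-t-\delta}.$$
In particular $T1\lesssim r^{-\delta}$, which proves (a) for the variable $y$. If an integration variable is restricted, the image of $1$ is largest at the origin, by Newton's theorem. Its value there tends to zero by dominated convergence. This proves (a), and shows that $T$ is compact.

The identity in (b) follows from Fubini's theorem and $TZ_l=Z_l$. The operator in (b) is Fredholm of index zero. For an element of its kernel, testing with $Z_l^*$ gives $\lambda=0$, so $\varphi=T\varphi$. Iterating the decay estimate gives $|\psi|\lesssim V$ and $|\varphi|\lesssim U$.

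Hence $(\varphi,\psi)$ solves the linearised system in $\mathcal D^{2,(q+1)/q}\times\mathcal D^{2,(p+1)/p}$. By the nondegeneracy theorem of [FKP], all such solutions are generated by scaling and translations. So $\varphi\in\operatorname{span}\{Z_l\}$, and the integral conditions force $\varphi=0$. ∎

### 3.3. The reduced function

For $\omega=(a,\xi,z)$ put
$$\bar u=\Big(\sum_iU_i^p\Big)^{1/p},\qquad h=\mathcal S(\bar u,z)-\bar u,\qquad Y_{il}=Y_l\circ x_i^{-1}.$$
Let $M_i\subset M$ be the set of points at least as close to $\xi_i$ as to any other centre. We call $B_i^R=x_i(B_R)$ the *cores*. When they are disjoint, $T_\omega^R$ denotes the operator that acts as $1_{B_R}T1_{B_R}$ on each core, in the coordinate $y$, and is zero elsewhere.

We solve
$$u-\mathcal S(u,z)=\sum_{i,l}\lambda_{il}Y_{il},\qquad a_i^{-2}\int(u^p-U_i^p)Y_{il}=0\quad\text{for all }i,l. \tag{3.3}$$

**Lemma 3.2.** *There is $C_0=C_0(N,p)\ge1$ with the following property. For each $\kappa>0$ there are $\kappa'>0$ and $R_0$, independent of $k$ and of the splitting of $K$, for which the following holds. Suppose that $R\ge R_0$, $\beta>0$, and that on an open set of parameters:*

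- **(R1)** *The cores are disjoint, $B_i^R\subset M_i$, and $\sum_{j\ne i}U_j\le\beta$ on $M_i$. Also $\|h\|_\infty\le\beta$ and $a_i(1+\beta)\le\kappa'$. If $M=\Omega$, then $U_i\le\beta$ outside $\Omega$.*
- **(R2)** *$\|\partial_u\mathcal S(u,z)-T_\omega^R\|_{L^\infty\to L^\infty}\le\kappa'$ whenever $\|u-\bar u\|_\infty\le2C_0\beta$.*

*Then (3.3) has a unique solution with $\|u-\bar u\|_\infty\le2C_0\beta$. It is $C^1$ in $\omega$ and satisfies $\|u-\bar u\|_\infty\le C_0\beta$ and $|\lambda_{il}|\le C_0\beta$. The symmetric function*
$$\Psi(\omega)=J(u^p,z)-kI_*$$
*satisfies $\partial_z\Psi=\partial_zJ(u^p,z)$ and*
$$\Big|\partial_{a_i}\Psi+\int_{B_R}(h\circ x_i)\,Z_0^*\Big|\le\kappa\beta,\qquad|\lambda_{il}|\lesssim|\partial_{a_i}\Psi|+\frac{\varepsilon_i}{a_i}|\partial_{\xi_i}\Psi|. \tag{3.4}$$

*Proof.* We use supremum norms, also in the index $i$. In this proof $o(1)$ refers to $\kappa'\to0$ and $R_0\to\infty$.

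On $B_i^1$ we have $a_iu=a_iU_i+O(a_i\beta)$, and $\varepsilon_i^N=a_i^{p+1}$. So $(\bar u,0)$ solves (3.3) up to an error $O(\beta)$. Throughout the ball, the derivative of (3.3) is within $o(1)$ of a block-diagonal operator. Its blocks are the identity outside the cores and, on each core, the operator of Lemma 3.1(b) with $T$ replaced by $1_{B_R}T1_{B_R}$.

By Lemma 3.1, the inverse of this operator is bounded independently of $k$ and of $R\ge R_0$. The contraction principle and the implicit function theorem give existence, uniqueness, the bounds and the $C^1$ dependence.

The function $\varphi=u-\bar u$ satisfies $\varphi-T_\omega^R\varphi-\sum\lambda_{il}Y_{il}=h+o(\beta)$. Testing with $Z_0^*$ on the $i$-th core and using Lemma 3.1, we get
$$\lambda_{i0}=-\int_{B_R}(h\circ x_i)Z_0^*+o(\beta).$$

For a derivative $\partial$ in $a_i$ or $\xi_i$, differentiating the constraints gives
$$\partial\Psi=\sum_{j,l}\lambda_{jl}\int Y_{jl}\,\partial(u^p)=\sum_l\lambda_{il}\Big[\int Y_{il}\,\partial(U_i^p)-\int(u^p-U_i^p)\,\partial Y_{il}\Big].$$
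Let $\partial$ run through $\partial_{a_i}$ and the components of $\varepsilon_ia_i^{-1}\partial_{\xi_i}$. By scaling, the brackets form the identity matrix up to $O(\varepsilon_i+a_i\beta)$. This proves (3.4). The formula for $\partial_z\Psi$ holds because the constraints do not involve $z$. ∎

By uniqueness, $\Psi$ does not depend on the choice of $\beta$ and $R$.

**Lemma 3.3.** *Fix $k$ and $\beta$. Let $\omega_n$ satisfy the hypotheses of Lemma 3.2, with solutions $u_n$. Suppose $z_n\to z$ and $a_n\to a\in[0,\infty)^k$. Let $k'$ be the number of indices with $a_i>0$, and suppose $\lambda_{il}\to0$ for these indices.*

*Then a subsequence of $u_n$ converges almost everywhere to a bounded function $u$ with $u=\mathcal S(u,z)$. Along it, $u_n^p\to u^p$ in $L^1$ and*
$$\partial_z\Psi(\omega_n)\to\partial_zJ(u^p,z),\qquad\Psi(\omega_n)\to J(u^p,z)-k'I_*.$$

*Proof.* Let $\mathcal V=\{i:a_i=0\}$. By (R1), $u_n=U_i+O(1)$ on $M_i$. So $u_n^p$ is bounded in $L^\alpha$, and in (II) $v_n$ is bounded in $L^{q+1}$. Since $K$ is compact on $L^1$, a subsequence of $\mathcal S(u_n,z_n)$ converges almost everywhere.

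The right side of the first equation in (3.3) tends to zero in $L^1$. Hence, along a subsequence, $u_n\to u$ almost everywhere with $u$ bounded. Moreover $u_n^p$ and $v_n^q$ converge in $L^1$. This gives $u=\mathcal S(u,z)$ and the convergence of $\partial_zJ$.

The function $|u_n|^{p+1}-\sum_{\mathcal V}U_i^{p+1}$ is bounded in absolute value by $C(1+\sum_{\mathcal V}U_i^p)$, which is uniformly integrable. Therefore
$$\int|u_n|^{p+1}\to\int|u|^{p+1}+(k-k')\int U^{p+1}.$$
Finally, at $f=u_n^p$,
$$J=\Big(\frac1\alpha-\frac1\mu\Big)\int|u_n|^{p+1}+\frac1\mu\int f\,(u_n-\mathcal S)+\text{remainder}.$$
The remainder is a continuous expression in $z_n$, $\int f$, $\int z_nf$ and $\int v_n^q$, so it passes to the limit. The middle term is $O(\sum a_i|\lambda_{il}|)$, which tends to zero. ∎

## 4. Estimates for the Neumann problem

Let $\rho(x)=\operatorname{dist}(x,\partial\Omega)$ and $H(x,y)=G(x,y)-\Gamma(x-y)$.

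**Lemma 4.1.** *If the additive constant in $G$ is large enough, then*
$$H(x,y)\asymp(|x-y|+\rho(y))^{2-N},\qquad|\nabla_xH(x,y)|\lesssim\frac{H(x,y)}{\rho(x)}, \tag{4.1}$$
$$\int_\Omega G(x,y)H(x,y)^q\,dx\ge\frac32\int_{\mathbb R^N\setminus\Omega}\Gamma(x-y)^{q+1}\,dx. \tag{4.2}$$

*Proof.* We use the standard bound $|G(x,y)|\lesssim|x-y|^{2-N}$ [DRW, Proposition 9]. Put $r=|x-y|+\rho(y)$. Since $\Delta_xH=|\Omega|^{-1}$, the maximum principle on $B(y,\rho(y)/2)$ improves this bound to $|H|\lesssim r^{2-N}$.

Take a sequence of pairs with $r\to0$, and rescale by $r$ about the boundary point nearest to $y$. By elliptic estimates, $r^{N-2}G(\cdot,y)$ subconverges to a Neumann Green function of a half-space that decays at infinity. By even reflection and Liouville's theorem, the limit is $\Gamma(\cdot-y)+\Gamma(\cdot-y^*)$, where $y^*$ is the mirror image of $y$.

Thus $r^{N-2}H\to\Gamma(x-y^*)$. The convergence is locally uniform away from $y$, and also near $y$ if the limiting pole is interior. This gives the lower bound in (4.1) for small $r$, and adding a constant gives it for all $r$. The gradient bound is the interior estimate for the Poisson equation.

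In a half-space, $G\ge2H$ and $\int H^{q+1}$ equals the integral on the right of (4.2). So (4.2) holds there with constant 2. Rescaling by $\rho(y)$ and using Fatou's lemma proves (4.2) for small $\rho(y)$. Increasing the additive constant proves it for all $y$. ∎

In particular $G\asymp\Gamma$. Write $G_{ij}=G(\xi_i,\xi_j)$ for $i\ne j$, and $G_{ii}=H(\xi_i,\xi_i)$. Define
$$P=\sum_j\big(V_j+\sigma a_jH(\cdot,\xi_j)\big),\qquad E_i=P-V_i,\qquad D_i=P^q-V_i^q.$$
Since $q\ge1$, we have $D_i\asymp P^{q-1}E_i$ and $D_i\ge E_i^q$.

In (I), set $w_i=E_i$ and $\tilde w_i=0$. In (II), set
$$w_i=KD_i+\int_\Omega H(\cdot,y)V_i(y)^q\,dy,\qquad\tilde w_i=\Gamma*(V_i^q1_{\mathbb R^N\setminus\Omega}),$$
so that $K(P^q)=U_i+w_i-\tilde w_i$. The potential felt by the $i$-th bubble is
$$\phi_i(a,\xi)=w_i(\xi_i).$$
Also put $d_i=\min\{\rho(\xi_i),\frac12\min_{j\ne i}|\xi_i-\xi_j|\}$.

In (II), fix $\gamma$ with $\frac{p+1}{q+1}<\gamma<\frac pq$. Then $1<\gamma<p$. In (I), all statements about $c_2$ are omitted. Call $\omega$ **$\theta$-admissible** if
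$$\max_i\phi_i\le\theta,\qquad A\le\theta^p,\qquad|c_1|\le\theta,\qquad|c_2|\le\theta^\gamma.$$
In this section $o(\cdot)$ refers to $\theta\to0$, *uniformly in $k$ and in admissible $\omega$*.

**Proposition 4.2.** *For small $\theta$ and $\theta$-admissible $\omega$, the following hold.*

(a) *$\varepsilon_i=o(d_i)$. There is a constant $Q\ge1$ such that $\phi_i(a',\xi)\le Q\theta$ for all $a'\le a$.*

(b) *Lemma 3.2 applies with $\beta=C\theta$ and $\kappa=o(1)$.*

(c) *The quantity $\Phi_i=\sigma c_1-\partial_{a_i}\Psi$ satisfies*
$$C^{-1}\phi_i-o(\theta)\le\Phi_i\le C\phi_i+o(\theta),\qquad\Phi_i(ta,\xi,z)\le t\,\Phi_i(a,\xi,z)+o(\theta),$$
*locally uniformly for $t\in(0,1]$.*

(d) *$\partial_{c_1}\Psi=\sigma A-|\Omega|c_1^p+o(\theta^p)$ and $\partial_{c_2}\Psi=-|\Omega|c_2^q+o(\theta^{\gamma q})$.*

(e) *The equation $u=\mathcal S(u,z)$ has a unique solution $u_z$ of size $O(\theta)$. With $j(z)=J(u_z^p,z)$,*
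$$\Psi(a,\xi,z)=j(z)+\int_0^1\sum_ia_i\,(\partial_{a_i}\Psi)(ta,\xi,z)\,dt. \tag{4.3}$$
*Moreover $j(z)\le0$ and $j(z)=-\frac{|\Omega|}{p+1}|c_1|^{p+1}+o(\theta^{p+1})$.*

*Proof.* We repeatedly use $|\Omega\cap B(x,r)|\gtrsim r^N$ for $x\in\Omega$ and bounded $r$. Let $U_i[r]$ denote the value of $U_i$ at distance $r$ from $\xi_i$, and put $\rho_i=\rho(\xi_i)$.

**Step 1: separation.** We claim that
$$w_i\gtrsim\sum_{j\ne i}U_j\ \text{ on }\Omega,\qquad\phi_i\gtrsim U_i[\rho_i]. \tag{4.4}$$
In (I) this is immediate. In (II), with $r=\varepsilon_j+|x-\xi_j|$, (3.1) gives
$$K(V_j^q)(x)\gtrsim r^{2-N}\int_{\Omega\cap B(\xi_j,r)}V_j^q\gtrsim U_j(x),$$
and $D_i\ge\sum_{j\ne i}V_j^q$. The same computation for the $H$-term, with $r=\varepsilon_i+\rho_i$, gives the second inequality.

Consequently $U_i[d_i]\lesssim\theta$. Since $a_i\le1$, this forces $\varepsilon_i=o(d_i)$.

**Step 2: proof of (a).** In (I), $\phi_i=(1+o(1))\sigma\sum_jG_{ij}a_j$, while $\phi_i(a',\xi)\le\sigma\sum_jG_{ij}a_j'$. This gives the claim.

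In (II), (3.2) shows that the bubbles with charges $a'\le a$ satisfy $V_j'\lesssim m_jV_j$, where
$$m_j=\max\{1,\ \varepsilon_j/|x-\xi_j|\}^{N/(q+1)}.$$
So, up to a constant, the integrands defining $\phi_i$ can increase only on the disjoint balls $B(\xi_j,\varepsilon_j)$. On each such ball, $D_i$ and $V_i$ are comparable to constants. The factor of increase is at most $Cm_j^q$. For $D_i$ on $B(\xi_i,\varepsilon_i)$, which is the only place where the kernel is singular, it is at most $Cm_i^{q-1}$. Since $q<p$,
$$\frac{Nq}{q+1}<N,\qquad\frac{N(q-1)}{q+1}<2. \tag{4.5}$$
Each integral therefore increases by at most a constant factor.

**Step 3: the error $h$.** We first show
$$w_i+\tilde w_i\lesssim\phi_i\quad\text{on }M_i. \tag{4.6}$$
Let $x\in M_i$ and $r=|x-\xi_i|$. Then $|\xi_i-\xi_j|\le2|x-\xi_j|$ for all $j$, which proves (4.6) in (I).

In (II), $\Gamma(x-y)\lesssim\Gamma(\xi_i-y)$ for $y\notin B(x,r/2)$. On $\Omega\cap B(x,r/2)$, the function $D_i$ is comparable to a constant, and both kernels have integral comparable to $r^2$. Hence $KD_i(x)\lesssim KD_i(\xi_i)$. For the other terms, use $H\lesssim\rho_i^{2-N}$ when $y\in B(\xi_i,\rho_i/2)$, and $H\lesssim\Gamma$ otherwise. By Newton's theorem these terms are $\lesssim U_i[\rho_i/2]\lesssim\phi_i$. This proves (4.6).

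In (II) we have $P^{q-1}\lesssim V_i^{q-1}+1+D_i$. So (3.2), (4.5) and (4.6) also give
$$K(P^{q-1})\lesssim1\quad\text{on }\Omega. \tag{4.7}$$

Next,
$$K(U_j^p)-V_j=\int_\Omega H(\cdot,y)U_j^p\,dy-\Gamma*(U_j^p1_{\mathbb R^N\setminus\Omega}).$$
Fix a small $\delta>0$. For $y\in B(\xi_j,\delta\rho_j)$ we have $H(x,y)=(1+O(\delta))H(x,\xi_j)$. The mass of $U_j^p$ outside this ball is $o(a_j)$. By Newton's theorem, its potential is $o(a_j)H(x,\xi_j)$. Letting $\delta\to0$ slowly, we obtain
$$K(U_j^p)=V_j+(1+o(1))\sigma a_jH(\cdot,\xi_j),\qquad K(\bar u^p)=V_i+(1+o(1))E_i. \tag{4.8}$$

In (II), it follows that $(K(\bar u^p))^q=P^q+o(1)D_i$. By (4.7), the constant $c_2$ changes $\mathcal S$ by $O(\theta^\gamma)=o(\theta)$. In both cases, therefore,
$$h=w_i-\tilde w_i-c_1-(\bar u-U_i)+o(\theta)\quad\text{on }M_i. \tag{4.9}$$
Together with (4.4) and (4.6), this proves (R1) with $\beta=C\theta$, for each fixed $R$ and small $\theta$.

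**Step 4: the cores.** Fix $R$. On $B_i^R$ we have $E_i=(1+o(1))E_i(\xi_i)$. We also have $\bar u-U_i=o(\theta)$ there, because $\bar u^p-U_i^p\lesssim\theta^p$.

In (II), put $\nu_i=\varepsilon_i^{N-2}a_i^{-2}E_i(\xi_i)$. Integrating $D_i\ge qV_i^{q-1}E_i$ against $\Gamma(\xi_i-\cdot)$ over $B_i^1$ gives $\nu_i\lesssim\phi_i$. Hence $E_i/V_i\le C_Ra_i\nu_i=o(1)$ on $B_i^R$, and
$$D_i=(q+o(1))V_i^{q-1}E_i(\xi_i)\ \text{ on }B_i^R,\qquad D_i=(1+o(1))V_j^q\ \text{ on }B_j^R\quad(j\ne i). \tag{4.10}$$

**Step 5: proof of (b).** It remains to check (R2). Let $\|u-\bar u\|_\infty\le2C_0\beta$. Put $L=|\log\theta|$ and $O_j=\{U_j\ge L\theta\}\subset B(\xi_j,d_j)$. Then $u=(1+O(1/L))U_j$ on $O_j$, and $|u|\lesssim L\theta$ outside $\bigcup O_j$. Using $U_j^{p-1}\le U_j^p/(L\theta)$ on $O_j$, and (4.8), we get
$$K(|u|^{p-1}1_{\Omega\setminus O_i})\lesssim\frac{E_i}{L\theta}+(L\theta)^{p-1},\qquad K(|u|^{p-1}1_{O_i})\lesssim\frac{V_i}{L\theta}, \tag{4.11}$$
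$$K(u^p)=(1+o(1))P+O((L\theta)^p). \tag{4.12}$$

Let $x\in M_i$ and $|\varphi|\le1$. In (I), $\partial_u\mathcal S\,\varphi=K(p|u|^{p-1}\varphi)$. By (4.11) and (4.6), the region $\Omega\setminus O_i$ contributes $o(1)$ at $x$.

In (II),
$$\partial_u\mathcal S\,\varphi=K\big(q|v|^{q-1}K(p|u|^{p-1}\varphi)\big),\qquad|v|\lesssim P+\theta^\gamma.$$
Here $|v|^{q-1}E_i\lesssim D_i+\theta^{\gamma q}$. By (4.6), (4.7) and (4.11), the part of the inner integral over $\Omega\setminus O_i$ contributes $O(1/L)+O((L\theta)^{p-1})$ at $x$. On the set $\{V_i\le E_i+\theta^\gamma\}$ we likewise have $|v|^{q-1}V_i\lesssim D_i+\theta^{\gamma q}$. So this set can then be removed from the outer integral at a cost $O(1/L)$. On its complement, $|v|\lesssim V_i$.

In both cases the remaining integrand is bounded by a constant times that of the rescaled operator $T$. By Lemma 3.1(a), we may restrict all variables to $B_i^R$ at a cost $C\tau(R)$. On $B_i^R$ nothing has been removed, and the ratios $G/\Gamma$, $u/U_i$ and $v/V_i$ tend to 1 uniformly. Thus
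$$\|\partial_u\mathcal S-T_\omega^R\|\le C\tau(R)+o(1).$$
Choosing $R$ large and then $\theta$ small proves (b).

**Step 6: proof of (c).** In (I), (3.4), (4.9) and Step 4 give
$$\Phi_i=\sigma\phi_i+o(\theta)=\sigma^2\sum_jG_{ij}a_j+o(\theta),$$
which proves (c).

In (II), let $R\to\infty$ so slowly, as $\theta\to0$, that Step 4 remains valid. Set $\Omega'=\Omega\setminus\bigcup_jB_j^R$ and
$$\phi_i^{\rm out}=\int_{\Omega'}\big(G(\xi_i,\cdot)D_i+H(\xi_i,\cdot)V_i^q\big),\qquad\phi_i^{\rm in}=\sum_jG_{ij}\,a_j^{\frac{p+1}{q+1}}\int_{B_R}V^q.$$
By (4.1) and (4.10), locally uniformly in $y$,
$$w_i(x_i(y))=\phi_i^{\rm out}+\phi_i^{\rm in}+\nu_i\,\Gamma*(qV^{q-1}1_{B_R})(y)+o(\theta). \tag{4.13}$$
Also $\tilde w_i(x_i(y))=\tilde w_i(\xi_i)+o(\theta)$. Since $|h|\lesssim\theta$ and $Z_0^*\in L^1$, these locally uniform expansions suffice to evaluate the integral in (3.4).

Now replace $a$ by $ta$, keeping the same balls. This only multiplies $R$ by a fixed factor. Outside the balls, $V_j=(1+o(1))\sigma a_j\Gamma(\cdot-\xi_j)$. Hence $\phi_i^{\rm out}$ and $\tilde w_i(\xi_i)$ are multiplied by $t^q(1+o(1))$. There are two cases.

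*Case $q\le\frac N{N-2}$.* Both $\int V^q$ and $\int\Gamma V^{q-1}$ diverge. The three terms in (4.13) are nonnegative and $O(\theta)$. Replacing $R$ by a radius that grows much more slowly therefore makes the second and third terms $o(\theta)$. So
$$\phi_i=\phi_i^{\rm out}+o(\theta),\qquad\Phi_i=\sigma\big(\phi_i^{\rm out}-\tilde w_i(\xi_i)\big)+o(\theta).$$
We have $D_i\ge(\sigma a_iH(\cdot,\xi_i))^q$ and $V_i\le\sigma a_i\Gamma(\cdot-\xi_i)$. Thus (4.2) gives $\tilde w_i(\xi_i)\le\frac23\phi_i$. Since $t^q\le t$, (c) follows.

*Case $q>\frac N{N-2}$.* Both integrals converge, and $\tilde w_i(\xi_i)\lesssim\rho_i^{2-N}\int_{\mathbb R^N\setminus\Omega}V_i^q=o(\phi_i^{\rm in})$. Differentiating $\int V_i^q=a_i^{(p+1)/(q+1)}\int V^q$ in $a_i$ gives
$$\int Z_0^*\;\Gamma*(qV^{q-1})=\frac{p+1}{q+1}\int V^q.$$
Hence
$$\Phi_i=\sigma\phi_i^{\rm out}+\sigma\phi_i^{\rm in}+\nu_i\,\frac{p+1}{q+1}\int V^q+o(\theta).$$
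By (4.13) at $y=0$, this is comparable to $\phi_i$, up to $o(\theta)$. The three terms are nonnegative and asymptotically homogeneous in $a$, of degrees $q$, $\frac{p+1}{q+1}$ and $\frac{p+1}{q+1}$. All three degrees are at least 1, so (c) follows.

**Step 7: proof of (d).** Let $u$ solve (3.3). In (II), $P\le\sigma\sum_ja_jG(\cdot,\xi_j)$ and (4.7) give $\int P^q\lesssim A$. By (4.12),
$$\|K(u^p)\|_q\lesssim\theta^{p/q}+(L\theta)^p=o(\theta^\gamma).$$
This gives the formula for $\partial_{c_2}\Psi=\int v^q$, and also $\|v^q\|_1=o(\theta)$.

In both cases, then, $\|\mathcal S(u,z)+c_1\|_1=o(\theta)$. Also $\|\bar u\|_1\lesssim A$, because $\bar u\le P$ in (I) and $\bar u\lesssim K(P^q)$ in (II). Since $\sum\varepsilon_i^N=o(1)$, the function $\varphi=u-\bar u$ satisfies $|\varphi|\lesssim\theta$ and $\|\varphi+c_1\|_1=o(\theta)$. For each $\delta>0$,
$$|u^p-\bar u^p-\varphi^p|\le\delta\bar u^p+C_\delta\theta^{p-1}\bar u.$$
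Integrating gives the formula for $\partial_{c_1}\Psi=\int u^p$.

**Step 8: proof of (e).** On functions of size $O(\theta)$, the map $\mathcal S(\cdot,z)$ has Lipschitz constant $O(\theta^{p-1})$. It has a unique fixed point there, and $u_z=-c_1+o(\theta)$. By (a), the points $(ta,\xi,z)$ with $0<t\le1$ are $Q\theta$-admissible. Lemma 3.3 with $k'=0$ gives $\Psi(ta,\xi,z)\to j(z)$ as $t\to0$. This proves (4.3).

For $f=u_z^p$, the equation gives $j(z)=-\frac1{p+1}\|f\|_\alpha^\alpha+\mathcal R$, where
$$\mathcal R=\frac12\int fKf\ \text{ in (I)},\qquad\mathcal R=\int\Big(v^qKf-\frac{|v|^{q+1}}{q+1}\Big)\ \text{ in (II)}.$$
The Young and Hardy–Littlewood–Sobolev inequalities give $\mathcal R\le C\|f\|_\alpha^\mu$. Since $\mu>\alpha$ and $f$ is small, $j\le0$. Finally, $|\mathcal R|$ is $O(\theta^{2p})$ in (I) and $O(\theta^{\gamma(q+1)})$ in (II). Both are $o(\theta^{p+1})$. ∎

## 5. Proof of Theorem A

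The hypotheses place us in case (I), or in case (II) with $q(N-3)\ge2$.

Take $Q$ from Proposition 4.2. Choose $C_1$ with $|\Omega|C_1^p>\sigma(3Q)^p$, then a large $C_2\ge1$, and then a small $\theta$. We apply Proposition 2.2 with no $\zeta$ variable and with
$$c_1=C_1\theta s_1,\qquad c_2=\theta^\gamma s_2,\qquad\Theta=\max\Big\{\frac{A^{1/p}}\theta,\ \frac{\max_i\phi_i}{C_2\theta}\Big\}.$$
A neighbourhood of $\mathcal D$ is $C\theta$-admissible, so $\Psi$ is defined there for every $k$.

**(H1) and (H2)** follow from Proposition 4.2(a) and (d), respectively.

**(H3).** At such a point, (H2) gives $|c_1|<C_1\theta$, and $\Phi_i\le\sigma c_1$ for all $i$. By (c), $\phi_i<C_2\theta$ if $C_2$ is large. So $\Theta\ge1$ means that $A\ge\theta^p$. By (d), $|\Omega|c_1^p=\sigma A+o(\theta^p)$. Then (c) and (e) give
$$\Psi\ge j(z)+\sigma c_1A\int_0^1(1-t)\,dt-o(\theta^{p+1})=\Big(\frac12-\frac1{p+1}\Big)\sigma c_1A-o(\theta^{p+1}).$$
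Thus $\Psi\ge\kappa_0\theta^{p+1}$, with $\kappa_0>0$ independent of $k$ and of small $\theta$. Fix such a $\theta$. Then (H3) holds whenever $\ell_1<\kappa_0\theta^{p+1}$.

**(H4).** On $\Sigma\cap\mathcal D$ we have $a_i=A/k$, and the centres lie in one fibre of $\pi$. In (I),
$$\phi_i\gtrsim\int_0^1\frac Ak\,n_i(r)\,r^{2-N}\,\frac{dr}r. \tag{5.1}$$
Averaging in $i$ and using (2.1) gives $\max_i\phi_i\gtrsim A\log k$ for large $k$.

In (II), $E_i\gtrsim\frac Akn_i(r)r^{2-N}$ on $\Omega\cap B(\xi_i,r)$. Since $\Gamma(x)\gtrsim\int_0^1r^{2-N}1_{\{|x|\le r\}}\frac{dr}r$, we get
$$\phi_i\ge K(E_i^q)(\xi_i)\gtrsim\int_0^1r^2\Big(\frac Ak\,n_i(r)\,r^{2-N}\Big)^q\frac{dr}r.$$
By Jensen's inequality, (2.1), and $q(N-3)\ge2$,
$$\max_i\phi_i\gtrsim A^q\int_{2C/k}^1r^{2-q(N-3)}\,\frac{dr}r\gtrsim A^q\log k.$$

In both cases $A\le A_k$ on $\Sigma\cap\mathcal D$, where $0<A_k\to0$. By (c) and (e), $\Psi\le C\theta A$ on $\mathcal D$. So (H4) holds with $\ell_1=C\theta A_k$ and any $\ell_0>0$. Fix $k=2^m$ so large that $\ell_1<\kappa_0\theta^{p+1}$.

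**(H5).** Choose $s_0$ so that $c_1=(\sigma A_0/|\Omega|)^{1/p}$ and $c_2=0$ on $\Lambda$.

For $\xi\in\mathcal C$ and $A\le1$ we have $\phi_i\le C_kA$. This is clear in (I). In (II) it follows from the bound $D_i\le C_kA(V_i^{q-1}+1)$ on $B(\xi_i,d_i)$, together with $K(V_j^{q-1})\lesssim1$ and $\int_\Omega V_j^q\le\sigma a_jK(V_j^{q-1})(\xi_j)\lesssim a_j$.

For small $A_0$, the points of $\Lambda$ are therefore admissible at the much smaller scale $\theta_0=CA_0^{1/p}$, with $\phi_i=o(\theta_0)$ as $A_0\to0$. Proposition 4.2 at that scale gives, uniformly on $\Lambda$,
$$\Psi=\frac p{p+1}\,\sigma c_1A_0+o(A_0^\alpha).$$
So (H5) holds for small $A_0$, with some $\ell_0\in(0,\ell_1]$.

**Conclusion.** Proposition 2.2 gives points $\omega_n$ satisfying (2.2). Pass to a subsequence along which $a_n$ and $z_n$ converge. By (3.4), $\lambda_{il}\to0$ for each index whose charge has a positive limit. Lemma 3.3 then gives a bounded critical point of $J$, and hence a classical solution, with
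$$J=k'I_*+\eta,\qquad0<\ell_0\le\eta\le\ell_1<\kappa_0\theta^{p+1}.$$
If $k'=0$, then $u=u_z$ and $J=j(z)\le0$, which is impossible. So at least one bubble survives. Passing to the limit in $\|u-\bar u\|_\infty\le C\theta$ gives $\max u\gtrsim\theta^{-p}$ and $-C\theta\le\min u<0$.

Now let $\theta\to0$ along a sequence. The numbers $\eta$ are positive and tend to zero, so we may take them strictly decreasing and less than $I_*$. The energies are then pairwise distinct modulo $I_*$. ∎

## 6. Proof of Theorem B

If $(M,g)$ is conformal to the round sphere, the result is Ding's theorem [D]. Otherwise, the Yamabe constant is strictly less than that of the sphere, by the theorems of Aubin and Schoen (see [LP]). The set $\mathcal M$ of positive least energy solutions is then nonempty and compact in $C^2(M)$.

Let $m_0$ be their energy, so that $\int w^{p+1}=Nm_0$ for $w\in\mathcal M$. The dual form of the sharp Yamabe inequality says that
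$$f\ne0,\quad\int|f|^\alpha=\int fKf\quad\Longrightarrow\quad\frac1\alpha\int|f|^\alpha-\frac12\int fKf\ge m_0, \tag{6.1}$$
with equality only for $f=\pm w^p$, $w\in\mathcal M$. Fix $b\ge1$ with $2/b\le w\le b/2$ for all $w\in\mathcal M$.

Let $K_1$ be a partial sum of the eigenfunction expansion of $e^{-tL_g}K$. The operator $K-e^{-tL_g}K=\int_0^te^{-t'L_g}dt'$ has norm $O(t)$ on $L^\infty$, and the expansion of the kernel of $e^{-tL_g}K$ converges uniformly. So
$$\epsilon_0=\|K_0\|_{L^\infty\to L^\infty}=\|K_0\|_{L^1\to L^1}$$
can be made arbitrarily small.

### 6.1. Estimates

Write $d$ for the distance of $g$, and put $\phi_i=\sigma\sum_{j\ne i}a_j\Gamma(d(\xi_i,\xi_j))$. Consider the open set of parameters
$$\max_i\phi_i<7b,\qquad A<4\delta,\qquad1/b<z<b. \tag{6.2}$$

**Lemma 6.1.** *If $\epsilon_0$ is small, and then $\delta$ is small, Lemma 3.2 applies on (6.2) with $\beta=\beta(M,g,b)$. The equation $u=\mathcal S(u,z)$ has a unique solution $u_z$ with $\|u_z\|_\infty\le2C_0\beta$, and $u_z=-z+O(\epsilon_0)$. Formula (4.3) holds with $j(z)=J(u_z^p,z)$. The solution $u$ of (3.3) satisfies*
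$$\big|\partial_{a_i}\Psi-\sigma\big(z(\xi_i)-\phi_i\big)\big|\le\frac\sigma{10b},\qquad\|u^p-u_z^p\|_1\lesssim A. \tag{6.3}$$

*Proof.* Here $o(1)$ refers to $\delta\to0$ with $K_1$ fixed, uniformly in $k$.

Since $a_i=\varepsilon_i^{(N-2)/2}$, the bound on $\phi_j$ gives $\varepsilon_i\lesssim d(\xi_i,\xi_j)^2$. So $\varepsilon_i=o(d(\xi_i,\xi_j))$ for $j\neq i$. For $x\in M_i$,
$$\sum_{j\ne i}U_j(x)\lesssim\sum_{j\ne i}a_j\,d(x,\xi_j)^{2-N}\lesssim\phi_i.$$

Conformal covariance, and the formula for the Laplacian of a radial function in normal coordinates, give
$$|L_gU_j-U_j^p|\lesssim a_j(\varepsilon_j+d(\cdot,\xi_j))^{4-N}.$$
In the locally conformally flat case, the right side can be replaced by $a_j$.

Choose $0<\mathfrak t<\frac{N-2}2$, requiring also $\mathfrak t\ge N-6$ if $g$ is not locally conformally flat. This is possible because then $N\le9$. The right side above is $\lesssim a_j(\varepsilon_j+d)^{-2-\mathfrak t}$. The kernel of $K$ is $O(d^{2-N})$, so
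$$|K(U_j^p)-U_j|\lesssim a_j(\varepsilon_j+d(\cdot,\xi_j))^{-\mathfrak t}.$$
By Hölder's inequality, the sum of these errors on $M_i$ is at most a constant times
$$a_i\varepsilon_i^{-\mathfrak t}+A^{1-\frac{\mathfrak t}{N-2}}\phi_i^{\frac{\mathfrak t}{N-2}}=o(1).$$
Also $K_1(\bar u^p)=o(1)$. Hence $h=\sum_jU_j-\bar u-z+o(1)$. This proves (R1) with some $\beta\ge b$ that depends only on $(M,g)$ and $b$.

On $B_i^R$ we have $\bar u-U_i=o(1)$ and $\sum_{j\ne i}U_j=\phi_i+o(1)$. To see the latter, fix a small $r$. Centres at distance greater than $r$ contribute $O(Ar^{2-N})$ to both sides. For the other centres, the corresponding terms have ratio $1+O(r)+o(1)$. Thus
$$h=\phi_i-z(\xi_i)+o(1)\quad\text{on }B_i^R. \tag{6.4}$$

For (R2), fix a large $L$ and put $O_j=\{U_j\ge L\beta\}\subset M_j$. For $x\in M_i$ and $|\varphi|\le1$, split $K_0(p|u|^{p-1}\varphi)(x)$ as follows.

- The complement of $\bigcup O_j$ contributes $O(\epsilon_0(L\beta)^{p-1})$.
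- Since $\int_{\cup O_j}|u|^{p-1}\lesssim A$, replacing $K_0$ by $K$ on $\bigcup O_j$ costs $o(1)$.
- The set $O_j$ contributes $\lesssim(L\beta)^{-1}a_j\,d(x,\xi_j)^{2-N}$. The sum over $j\ne i$ is $O(1/L)$.
- The set $O_i$ contributes $T_\omega^R\varphi(x)+O(\tau(R))+o(1)$, as in Step 5 of Section 4. Here we use that the kernel of $K$ is asymptotic to $\Gamma(d)$ on the diagonal.

Choose $\kappa$ with $\kappa\beta<\sigma/(20b)$, then $R$ and $L$ large, then $\epsilon_0$ small, and finally $\delta$ small. Then (R2) holds, and (3.4) and (6.4) give the first estimate in (6.3). The statements about $u_z$ follow from the contraction principle, and (4.3) follows from Lemma 3.3.

Finally, with $C$ independent of $\epsilon_0$,
$$|u^p-u_z^p|\le C\bar u^p+C|u-u_z|,\qquad\|u-u_z\|_1\le\epsilon_0\|u^p-u_z^p\|_1+C\sum_i\varepsilon_i^N.$$
For small $\epsilon_0$, these give the second estimate in (6.3). ∎

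### 6.2. The background

For $w\in\mathcal M$ put $z_w=K_1(w^p)=w+O(\epsilon_0)$. Then $u_{z_w}=-w$, and $z_w$ is a critical point of $j$ with $j(z_w)=m_0$. Also
$$\int z_wK_1^{-1}z_w=\int w^pK_1(w^p)=Nm_0+O(\epsilon_0).$$

Fix $0<\tau_0<\frac1{20}$ with $p(1-5\tau_0)^{p-1}>1$. For $|t-1|\le5\tau_0$, the function $u_t=u_{tz_w}$ satisfies $u_t=-tw+O(\epsilon_0)$ and $\partial_tu_t=-w+O(\epsilon_0)$. With $f=u_t^p$, we have $\partial_tj(tz_w)=\int z_wf+t\int z_wK_1^{-1}z_w$. Therefore
$$\partial_t^2j(tz_w)=Nm_0(1-pt^{p-1})+O(\epsilon_0), \tag{6.5}$$
$$\int|f|^\alpha-\int fKf=Nm_0(t^{p+1}-t^{2p})+O(\epsilon_0). \tag{6.6}$$

Identify the affine hyperplane $\{\zeta\in E:\int\zeta=1\}$ with $\mathbb R^{n''}$, and use the coordinates
$$z(s,\zeta)=(1+\tau_0s)\Big(\frac{Nm_0}{\int\zeta K_1^{-1}\zeta}\Big)^{1/2}\zeta.$$
The points $z_w$ have $s=O(\epsilon_0)$. Their $\zeta$-coordinates form a compact set $\mathcal Z$.

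Now fix $K_1$ with $\epsilon_0$ small. By (6.5), (6.6) and continuity, there is $r_0>0$ such that the following hold whenever $\operatorname{dist}(\zeta,\mathcal Z)\le4r_0$.

- $1/b<z(s,\zeta)<b$ for $|s|\le4$.
- On $[-4,4]$ the function $s\mapsto j$ is uniformly strictly concave. Its maximum $\bar j(\zeta)$ is attained at a point $s_0(\zeta)\in(-\frac12,\frac12)$, which depends continuously on $\zeta$.
- For some $s\in(-1,1)$, the function $f=u_z^p$ satisfies $\int|f|^\alpha=\int fKf$.

At this last point, (6.1) gives
$$j(z)\ge\min_{z'}J(f,z')=\frac1\alpha\int|f|^\alpha-\frac12\int fKf\ge m_0.$$
Since $f<0$, equality throughout forces $f=-w^p$ and $z=z_w$ for some $w\in\mathcal M$. Thus $\bar j\ge m_0$, with equality exactly on $\mathcal Z$. By compactness, there is $m_1>m_0$ such that
$$\bar j(\zeta)\ge m_1\quad\text{when }r_0\le\operatorname{dist}(\zeta,\mathcal Z)\le3r_0. \tag{6.7}$$

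### 6.3. The min-max

Extend $s_0$ continuously to $\mathbb R^{n''}$ and choose $\zeta_0\in\mathcal Z$. For a small fixed $\delta$, apply Proposition 2.2 with $n'=1$, $Q=1$ and
$$\Theta=\max\Big\{\frac A\delta,\ \frac{\max_i\phi_i}{2b},\ \frac{\operatorname{dist}(\zeta,\mathcal Z)}{r_0}\Big\}.$$

**(H1)** is clear. By (6.3), $\partial_s\Psi=\partial_sj+O(A)$, which gives **(H2)** for small $\delta$.

**(H3).** If $\partial_{a_i}\Psi\ge0$ for all $i$, then $\phi_i\le z(\xi_i)+\frac1{10b}<2b$. Since $\phi_i$ is linear in $a$, (4.3) and (6.3) give
$$\Psi\ge j(z)+\sigma\sum_ia_i\Big(z(\xi_i)-\frac{\phi_i}2-\frac1{10b}\Big)\ge j(z)+\frac{\sigma A}{3b}.$$
If also $\partial_s\Psi=0$, then $|\partial_sj|\lesssim A$, and strict concavity gives $j(z)\ge\bar j(\zeta)-CA^2$. For small $\delta$ we obtain $\Psi\ge\bar j(\zeta)+\frac{\sigma A}{4b}$. By (6.7), (H3) holds whenever
$$\ell_1<\min\Big\{m_1,\ m_0+\frac{\sigma\delta}{4b}\Big\}. \tag{6.8}$$

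**(H4).** Estimate (5.1) holds here too, so $A\le A_k$ on $\Sigma\cap\mathcal D$, with $0<A_k\to0$. On this set $\Psi\le\bar j(\zeta_0)+CA=m_0+CA$. So (H4) holds with $\ell_1=m_0+CA_k$ and any $\ell_0>m_0$. Condition (6.8) holds for all large $k$.

**(H5).** On $\Lambda$ we have $\phi_i\le C_kA_0$. For small $A_0$, (4.3) and (6.3) give $\Psi\ge\bar j(\zeta)+\frac{\sigma A_0}{2b}$ on $\Lambda\cap\mathcal D$. With (6.7) and (6.8), this proves (H5) for $\ell_0=m_0+\frac{\sigma A_0}{2b}\le\ell_1$.

**Conclusion.** As in Section 5, Proposition 2.2 and Lemma 3.3 give, for each large $k=2^m$, a solution $u$ of (1.3) with energy
$$m_0+k'I_*+\eta_k,\qquad0<\eta_k\le CA_k.$$

We claim that $k'\ge1$ for large $k$. If $k'=0$, then $u=u_z$, and $m_0+\eta_k$ is a critical value of $j$ on the fixed compact set $\{|s|\le3,\ \operatorname{dist}(\zeta,\mathcal Z)\le3r_0\}$. The function $u_z$ is negative and bounded away from zero, so $j$ is real analytic by the analytic implicit function theorem. A real-analytic function has only finitely many critical values on a compact set [SS]. Since $0<\eta_k\to0$, the claim follows.

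A bubble therefore survives, and $\max u\ge U(0)/(3\delta)-C_0\beta>0$. On the other hand, (6.3) passes to the limit and gives $\int u^p\le\int u_z^p+C\delta<0$. So $u$ changes sign.

Along a subsequence, $\eta_k$ is strictly decreasing and less than $I_*$. The corresponding energies are pairwise distinct. ∎
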